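\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ob}{\overline\Omega}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Stability versus blow-up for IPM]{A sharp geometric threshold between stability and generic blow-up for the incompressible porous media equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{76S05, 35Q35, 35B44, 35B35}
\keywords{Porous media equation, stable stratification, finite-time blow-up, corner domains}

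\begin{abstract}
We study the incompressible porous media (IPM) equation near a strictly decreasing stratified density, in a bounded planar domain with acute corners. If some corner has one ascending and one descending edge, an open and dense set of small smooth perturbations blows up in finite time. For a generic perturbation of size $\eps$ the lifespan is $(1+o(1))\sigma^{-1}\log(1/\eps)$, with $\sigma$ explicit. If instead the only corners are the top and the bottom of the domain and no tangent is horizontal, every small smooth perturbation converges to its stratified rearrangement. For convex domains with two acute corners we obtain a necessary and sufficient condition for asymptotic stability.

Both behaviors are governed by one number attached to each corner. It appears in a closed ODE at the corner, and we prove that it also determines the growth of the full linearized flow in a scale-invariant space.
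\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The IPM equation in a container}
We consider the IPM equation in a bounded, simply connected domain $\Omega\subset\mathbb R^2$:
\begin{equation}\label{IPM}
\begin{cases}
\rho_t+u\cdot\nabla\rho=0,\quad u=-\nabla p-\rho e_2,\quad \dv u=0&\text{in }\Omega,\\
u\cdot n=0\ \text{ on }\partial\Omega,\qquad \rho(0)=\rho_0.
\end{cases}
\end{equation}
Equivalently, $u=\nabla^\perp\Psi$, where $\Delta\Psi=-\partial_1\rho$ and $\Psi|_{\partial\Omega}=0$. Every function of $x_2$ is a steady state. We fix a smooth one, $\rho_s$, with
\begin{equation}\label{stable}
b(x_2):=-\rho_s'(x_2)>0\quad\text{on }\Ob .
\end{equation}
It minimizes the potential energy $\int\rho x_2$ among its rearrangements, and this energy decreases along the flow. One therefore expects $\rho_s$ to be asymptotically stable.

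In flat geometries the expectation is correct. Elgindi \cite{E} proved it for the linear profile on $\mathbb R^2$ and $\mathbb T^2$, and Castro--C\'ordoba--Lear \cite{CCL} and Park \cite{P} treated the periodic channel. Bianchini--Jo--Park--Wang \cite{BJPW} covered general uniformly decreasing profiles on $\mathbb T\times\mathbb R$ in $H^k$ for every $k>2$, a range that is optimal in view of \cite{KY,BCM}. Sharp results on the plane followed in \cite{BCSW,LL}. Banihashemi--Mohammadkhani--Nguyen \cite{BMN} asked whether monotonicity of the profile is what separates stable from unstable stratifications. They showed that in the channel it essentially is.

Singularities are now also known to occur. Following the forced constructions \cite{CM,ABC}, Zheng \cite{Z} and Dai \cite{Dai} constructed particular smooth periodic data that blow up without forcing. In sectors, Elgindi--Jeong \cite{EJ} proved blow-up for the Boussinesq system, and observed that at an acute corner the first derivatives solve a closed ODE \cite[Section 7]{EJ}. Dembski \cite{De} proved blow-up for Lipschitz solutions of IPM that vanish on the boundary of a sector, and remarked that an ODE argument suffices if the vanishing is not required. None of these blow-up results is a statement about small smooth perturbations of a stable stratification.

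We show that stability and blow-up meet at the energy minimizer itself. Condition \eqref{stable} does not imply stability, even in a convex container. The same container may be asymptotically stable in one position and produce generic blow-up after it is rotated.

\subsection{Main theorems}
Throughout, $\Omega$ is an \emph{acute domain}. This means that $\partial\Omega$ is a simple closed curve made of finitely many regular arcs, each $C^\infty$ up to its endpoints, and that the arcs meet at a nonempty set $\mathcal P$ of corners with interior angles $\gamma_P\in(0,\pi/2)$. Fix $\alpha\in(0,1)$ with $2+\alpha<\pi/\gamma_P$ for all $P$. Then \eqref{IPM} is locally wellposed in $C^{1,\alpha}(\Ob)$, and the lifespan $T^*(\rho_0)$ is finite only if
\begin{equation}\label{BKM}
\int_0^{T^*}\|\nabla\rho(t)\|_{L^\infty}\,dt=\infty;
\end{equation}
see Proposition~\ref{lwp}. Write the tangent sector at $P$ as $\vartheta_1<\vartheta<\vartheta_2=\vartheta_1+\gamma_P$, with angles measured from $e_1$, and set
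\begin{equation}\label{sigma}
\sigma_P:=-b(P)\,\frac{\sin\vartheta_1\sin\vartheta_2}{\cos\gamma_P},\qquad \sigma:=\max_{P\in\mathcal P}\sigma_P .
\end{equation}
Thus $\sigma_P>0$ if one edge ascends from $P$ and the other descends, $\sigma_P=0$ if one edge is horizontal at $P$, and $\sigma_P<0$ otherwise. The sign does not depend on $\rho_s$.

\begin{theorem}\label{thm:blowup}
Let $\Omega$ be an acute domain and let $\rho_s$ satisfy \eqref{stable}.
\begin{enumerate}
\item[(i)] Suppose $\sigma_P>0$. There is $\eps_0>0$ such that $T^*(\rho_0)<\infty$ for every $\rho_0\in C^{1,\alpha}(\Ob)$ with
\[
\|\rho_0-\rho_s\|_{C^1}<\eps_0,\qquad \partial_1\rho_0(P)\ne0.
\]
If $\sigma_P=0$, the same holds for one of the two signs of $\partial_1\rho_0(P)$.
\item[(ii)] Suppose $\sigma=\sigma_P>0$. For every $\theta\in C^\infty(\Ob)$ with $\partial_1\theta(P)\neq0$,
\[
\lim_{\eps\to0^+}\frac{T^*(\rho_s+\eps\theta)}{\log(1/\eps)}=\frac1\sigma .
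\]
\item[(iii)] Suppose $\sigma>0$. There are $\theta\in C_c^\infty(\Omega)$, $c>0$ and $\eps_n\to0$ such that the solutions with data $\rho_s+\eps_n\theta$ satisfy $\sup_{t<T^*}\|\partial_1\rho(t)\|_{L^\infty}\ge c$.
\end{enumerate}
\end{theorem}

We call an acute domain \emph{upright} if
\[
\Omega=\{h_-<x_2<h_+,\ a_-(x_2)<x_1<a_+(x_2)\},\qquad a_\pm\in C^\infty([h_-,h_+]),
\]
where the width $w:=a_+-a_-$ is positive in $(h_-,h_+)$ and has simple zeros at $h_\pm$. In this case $\sigma<0$. Let $\rho_0^*$ be the decreasing function of $x_2$ that has the same distribution in $\Omega$ as $\rho_0$. It is the analogue of the measure-preserving stratification in \cite{P,BJPW}.

\begin{theorem}\label{thm:stable}
Let $\Omega$ be upright, let $\rho_s$ satisfy \eqref{stable}, and let $\ell\ge2$ be an integer. There are $\eps_0,C>0$ with the following property. If $\rho_0\in C^\infty(\Ob)$ and $\eps:=\|\rho_0-\rho_s\|_{C^{2\ell+5}}\le\eps_0$, then $T^*(\rho_0)=\infty$, $\|\rho_0^*-\rho_s\|_{C^1}\le C\eps$, and
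\begin{equation}\label{decay}
\|\rho(t)-\rho_0^*\|_{C^1(\Ob)}+\|u(t)\|_{C^1(\Ob)}\le C\eps(1+t)^{-\ell}\quad\text{for all }t\ge0.
\end{equation}
No boundary or compatibility condition is imposed on $\rho_0$.
\end{theorem}

\begin{corollary}\label{cor}
Let $\Omega$ be a convex acute domain with at least two corners. If $\sigma<0$, then $\rho_s$ is asymptotically stable in the sense of Theorem~\ref{thm:stable}. If $\sigma\ge0$, then every $C^\infty$ neighborhood of $\rho_s$ contains a nonempty open set of data that blow up in finite time. Every acute triangle, in every position, falls in the second case.
\end{corollary}

\begin{remark}
Let $\rho_s=-x_2$, and let $\Omega$ be the intersection of two equal discs, with corner angle $\gamma<\pi/2$. Suppose the segment joining the corners makes an angle $\phi\in[0,\pi/2]$ with the horizontal. Then
\[
\sigma=\frac{\cos2\phi-\cos\gamma}{2\cos\gamma},
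\]
so stability holds exactly for $\phi>\gamma/2$. For $\phi<\gamma/2$, the affine datum $-x_2+\eps x_1$ blows up for every small $\eps\neq0$. The energy does not detect this, since $\frac d{dt}\|\rho+x_2\|_{L^2}^2=-2\|u\|_{L^2}^2$ up to the singular time.
\end{remark}

\begin{remark}
The closed ODE behind Theorem~\ref{thm:blowup}(i) is an idea of Elgindi--Jeong. In \cite{EJ,De} one edge of the relevant acute sector is parallel to gravity, which forces $\sigma_P<0$. The new point in (i) is that for other orientations the stable stratification is a repelling equilibrium of the ODE. Parts (ii) and (iii) and Theorem~\ref{thm:stable} concern the whole solution and do not follow from the ODE. A version of (i) for the Boussinesq system is proved in Appendix~\ref{app}.
\end{remark}

\begin{remark}
The corner is essential to our argument, and we do not obtain an open set of singular solutions in a smooth domain. We do not identify the blow-up profile, nor claim that the first singularity lies exactly at $P$. The number of derivatives in Theorem~\ref{thm:stable} has not been optimized.
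\end{remark}

\subsection{Overview of the proof}

\subsubsection{The linearized equation}
The linearized stream function solves $\Delta\psi_t+b\,\partial_1^2\psi=0$. A Laplace transform in time leads to
\begin{equation}\label{Az}
\mathcal A_z:=z\Delta+b\,\partial_1^2 .
\end{equation}
For $z>0$, the operator frozen at $P$ becomes a multiple of the Laplacian after stretching $x_2$ by $\kappa=(1+b(P)/z)^{1/2}$. This widens a corner with $\sigma_P>0$, and the angle passes $\pi/2$ exactly at $z=\sigma_P$. Beyond a right angle, solutions of the Dirichlet problem generally have unbounded second derivatives. This is the source of the instability.

Upper bounds require complex $z$, for which the stretched angle is complex. We show that its reciprocal is a Pick function of a suitable variable, which reduces the question to real angles. It follows that there is no spectrum to the right of $\max\{\sigma,0\}$. In an upright domain we also prove a uniform resolvent estimate near $z=0$. It gives decay $t^{-\ell}$ at the cost of $2\ell$ derivatives.

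\subsubsection{Nonlinear analysis}
These linear bounds are not energy estimates, so they cannot absorb the derivative lost by $u\cdot\nabla\rho$. We therefore work with the Lagrangian displacement, whose equation loses no derivatives, in the spirit of Ebin--Marsden \cite{EM}. For Theorem~\ref{thm:stable} we label the particles by an area-preserving map that takes $\rho_0^*$ to $\rho_0$. With these labels the entire displacement decays, and Duhamel's formula closes the estimates.

\subsection{Notations}
We write $\nabla^\perp=(-\partial_2,\partial_1)$, $\curl v=\partial_1v_2-\partial_2v_1$ and $\{f,g\}=\partial_1f\partial_2g-\partial_2f\partial_1g$. The solution operator of the Dirichlet Laplacian, with values in $H^1_0(\Omega)$, is $\Delta_D^{-1}$. Constants $c,C$ may depend on $\Omega$, $\rho_s$ and the indices of the norms.

\section{Preliminaries}

\subsection{Weighted Sobolev spaces}
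Let $r$ be smooth and positive on $\Ob\setminus\mathcal P$, with $r=|x-P|$ near each corner. Near $P$ we have $\Omega=\{d_1>0,\ d_2>0\}$, where $d_1,d_2$ are the signed distances to smooth extensions of the two arcs. Fix $d\in C_c^\infty(\mathbb R^2)$ such that $d=0$ on $\partial\Omega$, $\nabla d\ne0$ on $\partial\Omega\setminus\mathcal P$, and $d=d_1d_2$ near each corner.

For a small $r_0>0$, define the cells
\[
\Omega_0=\{r>r_0/2\},\qquad \Omega_j=\{2^{-j-1}r_0<r<2^{1-j}r_0\}\quad(j\ge1).
\]
Let $(\varphi_j)$ be a subordinate partition of unity with $|\nabla^l\varphi_j|\le C_l2^{jl}$. For an integer $m\ge0$ and $\beta\in\mathbb R$, set
\[
[f]_{m,j}^2=\sum_{l\le m}\int_{\Omega_j}r^{2l-2}|\nabla^lf|^2,\qquad
\|f\|_{K^m_\beta}^2=\sum_j4^{j\beta}[f]_{m,j}^2,\qquad
\|f\|_{m,\beta}=\sup_j2^{j\beta}[f]_{m,j}.
\]
The space defined by the last norm is $V^m_\beta$. After dilation by $2^j$, the components of $\Omega_j$ are uniformly Lipschitz domains on which $[\,\cdot\,]_{m,j}$ is equivalent to the $H^m$ norm. The Sobolev and Moser inequalities on each cell give
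\begin{equation}\label{product}
|f|\le Cr^\beta\|f\|_{2,\beta},\qquad
\|fg\|_{m,\beta+\beta'}\le C\big(\|f\|_{2,\beta}\|g\|_{m,\beta'}+\|f\|_{m,\beta}\|g\|_{2,\beta'}\big).
\end{equation}
In particular $\|\cdot\|_{3,1}$ controls the Lipschitz norm. These spaces are Sobolev analogues of the scale-invariant H\"older spaces in \cite{EJ}. Stream functions will lie in
\[
Y^m:=\{\chi\in V^m_2:\ \chi|_{\partial\Omega}=0\},\qquad m\ge2 .
\]

\begin{lemma}\label{transfer}
Let $\eta>0$. Suppose a linear map $S$ is bounded from $K^m_{\beta\pm\eta}$ to $K^{m'}_{\beta'\pm\eta}$ for both signs, with norm at most $M$. Then it is bounded from $V^m_\beta$ to $V^{m'}_{\beta'}$, with norm at most $C_\eta M$.
\end{lemma}

\begin{proof}
For $f\in V^m_\beta$, the series $f=\sum_i\varphi_if$ converges in $K^m_{\beta-\eta}$. The two bounds give $2^{j\beta'}[S(\varphi_if)]_{m',j}\le CM2^{-\eta|i-j|}\|f\|_{m,\beta}$. Sum over $i$.
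\end{proof}

\subsection{Elliptic estimates}
Let $\mathcal A=\sum\partial_i(a_{ij}\partial_j)$ have complex coefficients in $C^\infty(\Ob)$. Assume that some constant multiple of $\mathcal A$ is strongly elliptic, that is, its coefficient matrix has uniformly positive Hermitian part. We call $\mu\in\mathbb C$ an \emph{exponent} at $P$ if the operator frozen at $P$ annihilates a nonzero function $r^\mu\phi(\vartheta)$ in the tangent sector that vanishes on both edges. We use the following classical theorem of Kondrat'ev; see \cite{K} and \cite[Chapter 6]{KMR}.

\begin{proposition}\label{kondratiev}
Let $m\ge0$ and $\beta>0$.
\begin{enumerate}
\item[(a)] Suppose no exponent of $\mathcal A$ satisfies $0\le\re\mu\le\beta$. Then the solution $f\in H^1_0(\Omega)$ of $\mathcal Af=g$ obeys $\|f\|_{K^{m+2}_\beta}\le C\|g\|_{K^m_{\beta-2}}$.
\item[(b)] Suppose $\beta<\pi/\gamma_P$ for all $P$. If $q\in H^1(\Omega)$ solves $\Delta q=g$ with $\partial_nq=W\cdot n$, then $\|\nabla q\|_{K^{m+1}_{\beta-1}}\le C\big(\|g\|_{K^m_{\beta-2}}+\|W\|_{K^{m+1}_{\beta-1}}\big)$.
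\end{enumerate}
\end{proposition}

\begin{lemma}\label{elliptic}
The map $\Delta:Y^{m+2}\to V^m_0$ is an isomorphism. If $k\ge1$ and $v,W\in V^k_1$ satisfy $v\cdot n=W\cdot n$ on $\partial\Omega$, then
\begin{equation}\label{divcurl}
\|v-\nabla^\perp\Delta_D^{-1}\curl v\|_{k,1}\le C\big(\|\dv v\|_{k-1,0}+\|W\|_{k,1}\big).
\end{equation}
Finally, $\Psi=\Delta_D^{-1}\omega$ satisfies
\begin{equation}\label{schauder}
\|\Psi\|_{C^{2,\alpha}(\Ob)}\le C\|\omega\|_{C^\alpha},\qquad
\|\nabla^2\Psi\|_{L^\infty}\le C+C\|\omega\|_{L^\infty}\log(e+\|\omega\|_{C^\alpha}).
\end{equation}
\end{lemma}

\begin{proof}
The exponents of $\Delta$ are the nonzero integer multiples of $\pi/\gamma_P$. By Proposition~\ref{kondratiev}(a) and Lemma~\ref{transfer}, $\Delta_D^{-1}$ maps $V^m_{\beta-2}$ to $V^{m+2}_\beta$ for $0<\beta<\min\pi/\gamma_P$. The first claim is the case $\beta=2$.

Since $\Omega$ is simply connected, the field on the left of \eqref{divcurl} equals $\nabla q$, where $\Delta q=\dv v$ and $\partial_nq=W\cdot n$. Fix $\phi\in C_c^\infty(\Omega)$ with integral one. For arbitrary $(g,W)$ let $S(g,W)=\nabla q$, where
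\[
\Delta q=g-\phi\int_\Omega(g-\dv W),\qquad \partial_nq=W\cdot n.
\]
Proposition~\ref{kondratiev}(b) with $\beta=2\pm\eta$ and Lemma~\ref{transfer} apply to $S$ and give \eqref{divcurl}.

For \eqref{schauder}, note that $\Delta d(P)=-2\cos\gamma_P\ne0$. Subtracting from $\Psi$ localized multiples of $d$, we may assume that $\omega$ vanishes on $\mathcal P$. Then $\|\omega\|_{0,\alpha}\le C\|\omega\|_{C^\alpha}$, so $|\Psi|\le Cr^{2+\alpha}\|\omega\|_{C^\alpha}$. Local Schauder estimates on the dilated cells bound $r^{-\alpha}|\nabla^2\Psi|$, and the $C^\alpha$ seminorm of $\nabla^2\Psi$ on each cell, by $C\|\omega\|_{C^\alpha}$. This gives the first estimate. For general $\omega$ we have $|\Psi|\le Cr^2\|\omega\|_{L^\infty}$. The second estimate follows from this and the usual local logarithmic estimate on each dilated cell.
\end{proof}

\subsection{Stratification in an upright domain}\label{sec:strip}
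Let $\Omega$ be upright, so that $r\simeq w$. We use the coordinates
\[
y=\frac{x_1-a_-(x_2)}{w(x_2)}\in(0,1),\qquad s=\int^{x_2}\frac{dh}{w(h)}\in\mathbb R .
\]
They satisfy
\begin{equation}\label{strip}
w\partial_1=\partial_y,\qquad w\partial_2=\partial_s-(a_-'+yw')\partial_y,\qquad dx=w^2\,dy\,ds .
\end{equation}
All $s$-derivatives of a smooth function of $x_2\in[h_-,h_+]$ are bounded. Hence $\|f\|_{K^m_\beta}$ is equivalent to the $H^m$ norm of $w^{-\beta}f$ on the strip $(0,1)\times\mathbb R$. Likewise $\|f\|_{m,\beta}$ is equivalent to the supremum of the $H^m$ norms of $w^{-\beta}f$ over unit squares.

\begin{lemma}\label{labels}
Let $k\ge3$ and $\rho_0\in C^\infty(\Ob)$, and suppose $\eps=\|\rho_0-\rho_s\|_{C^{k+2}}$ is small. Then $\rho_0^*$ is smooth, and there is an area-preserving homeomorphism $X_0$ of $\Ob$, with $X_0-\id\in V^m_1$ for all $m$, such that
\[
\rho_0\circ X_0=\rho_0^*,\qquad \|X_0-\id\|_{k,1}+\|\rho_0^*-\rho_s\|_{C^{k+1}}\le C\eps .
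\]
\end{lemma}

\begin{proof}
Let $R=[0,1]\times[h_-,h_+]$ and $\Pi(y,h)=(a_-(h)+yw(h),h)$. The map $\Pi$ collapses the horizontal sides of $R$ to the corners and pulls the area back to $w\,dy\,dh$. Add to $\rho_s$ an affine function of $x_2$, of size $O(\eps)$, so that the result $\tilde\rho$ equals $\rho_0$ at both corners. Since $\rho_0\circ\Pi$ is strictly decreasing in $h$, the relation $\rho_0(\Pi(y,f(y,h)))=\tilde\rho(h)$ defines a smooth $f$ with
\[
f(y,h_\pm)=h_\pm,\qquad \|f-h\|_{C^{k+2}}\le C\eps .
\]
Put $J=w(f)\partial_hf/w(h)$ and $\bar J=\int_0^1J\,dy$. The function $w(f)-w(h)$ vanishes at $h_\pm$, so division by $w$ costs one derivative. Thus $\|J-1\|_{C^{k+1}}\le C\eps$.

Let $\mathcal W(h)=\int_{h_-}^hw$, and define $H$ by $\mathcal W(H(h))=\int_{h_-}^hw\bar J$. At $h_+$ the right side is $|\Omega|$, so $H(h_\pm)=h_\pm$. We claim that $\|H-\id\|_{C^{k+1}}\le C\eps$. This is clear away from the endpoints. Near $h_-$, rescale the integral to $[0,1]$ to write the right side as $\mathcal W(h)(1+e(h))$ with $\|e\|_{C^{k+1}}\le C\eps$. The claim follows there because $\sqrt{\mathcal W}$ is a smooth coordinate. Near $h_+$ use $|\Omega|-\mathcal W$ instead.

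The maps
\[
F_1(y,h)=(y,f(y,h)),\qquad F_2(y,h)=\Big(\bar J(h)^{-1}\int_0^yJ(y',h)\,dy',\ H(h)\Big)
\]
are diffeomorphisms of $R$ that preserve each side, and both pull $w\,dy\,dh$ back to $wJ\,dy\,dh$. Set $F=F_1\circ F_2^{-1}$ and $X_0=\Pi\circ F\circ\Pi^{-1}$. Then $X_0$ preserves area and $\rho_0\circ X_0=\tilde\rho\circ H^{-1}$, which is therefore $\rho_0^*$. Finally, $\Pi\circ F-\Pi$ is smooth, is $O(\eps)$ in $C^{k+1}(R)$, and vanishes on the horizontal sides. Its derivatives $\partial_y^i(w\partial_h)^l$ are thus $O(w)$ for all $i,l$, and $O(\eps w)$ for $i+l\le k$.
\end{proof}

\section{Local wellposedness and the dynamics at a corner}

\begin{proposition}\label{lwp}
For $\rho_0\in C^{1,\alpha}(\Ob)$ there is a unique maximal solution with
\[
\rho,u\in L^\infty_{loc}([0,T^*);C^{1,\alpha}(\Ob))\cap C([0,T^*);C^1(\Ob)).
\]
If $T^*<\infty$, then \eqref{BKM} holds. If $\rho_0\in C^\infty(\Ob)$ and $\Phi_t$ is the flow of $u$, then for every $l\ge0$, locally uniformly in $t\in[0,T^*)$,
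\begin{equation}\label{conormal}
|\nabla^lu|+|\nabla^l(\Phi_t-\id)|\le C_lr^{1-l}.
\end{equation}
\end{proposition}

\begin{proof}
Given \eqref{schauder}, this is the standard construction. The velocity is $C^{1,\alpha}$ and tangent to each arc. It therefore vanishes on $\mathcal P$, and its flow preserves $\Ob$. The field $G=\nabla^\perp\rho$ solves $G_t+u\cdot\nabla G=G\cdot\nabla u$. Integration along trajectories gives
\begin{equation}\label{apriori}
\|G(t)\|_{C^\alpha}\le\|G(0)\|_{C^\alpha}+C\int_0^t\big(\|\nabla u\|_{L^\infty}\|G\|_{C^\alpha}+\|G\|_{L^\infty}\|\nabla u\|_{C^\alpha}\big)\,dt'.
\end{equation}
Hence the iterates $\rho^{n+1}_t+u^n\cdot\nabla\rho^{n+1}=0$ are bounded in $C^{1,\alpha}$ for a time depending only on $\|\rho_0\|_{C^{1,\alpha}}$. Differences satisfy $\frac d{dt}\|\delta\rho\|_{L^2}\le\|\nabla\rho\|_{L^\infty}\|\delta u\|_{L^2}$, and the map $\rho\mapsto u$ is a contraction in $L^2$. This gives convergence and uniqueness. Continuity in $C^1$ follows by interpolation. Combining \eqref{apriori}, \eqref{schauder} and Gr\"onwall's inequality yields \eqref{BKM}.

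For \eqref{conormal}, let $|f|_m$ be the supremum of the $C^{m,\alpha}$ norms of $f$ over the dilated cells. Local Schauder estimates and $|\Psi|\le Cr^2\|G\|_{L^\infty}$ give $|\nabla u|_m\le C|G|_m$. Since $|u|\le Cr\|\nabla u\|_{L^\infty}$, the weight $r$ changes by a bounded factor along trajectories. Differentiate the equation for $G$ $m$ times and multiply by $r^m$. The resulting analogue of \eqref{apriori} is linear in $|G|_m$ and $|\nabla u|_m$, with coefficients controlled by the norms of order $m-1$. By induction on $m$, all these norms are bounded for the iterates on the same time interval. This gives the bound on $u$. The bound on $\Phi_t$ follows by differentiating $\partial_t\Phi_t=u\circ\Phi_t$.
\end{proof}

Fix a corner $P$, write $\gamma=\gamma_P$, and let $\tau_i=(\cos\vartheta_i,\sin\vartheta_i)$. Define
\[
A(t)=\frac{\sin\vartheta_2}{2\cos\gamma}\,\tau_1\cdot\nabla\rho(t,P),\qquad
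B(t)=\frac{\sin\vartheta_1}{2\cos\gamma}\,\tau_2\cdot\nabla\rho(t,P),
\]
with initial values $A_0,B_0$. For $\rho=\rho_s$ we have $A=B=\sigma_P/2$. Since $\sin\gamma\,e_1=\sin\vartheta_2\,\tau_1-\sin\vartheta_1\,\tau_2$,
\begin{equation}\label{AminusB}
A-B=\tfrac12\tan\gamma\;\partial_1\rho(t,P).
\end{equation}

\begin{proposition}\label{ode}
If $A_0\ne B_0$ and $\max\{A_0,B_0\}>0$, then
\begin{equation}\label{TP}
T^*(\rho_0)\le T_P:=\int_{\max\{A_0,B_0\}}^\infty\frac{da}{a^2-A_0B_0}<\infty .
\end{equation}
\end{proposition}

\begin{proof}
Let $M=Du(t,P)$. Differentiating $u\cdot n=0$ along each arc and using $u(t,P)=0$, we see that $\tau_1$ and $\tau_2$ are eigenvectors of $M$. Since $M$ is trace free, $M\tau_1=-\lambda\tau_1$ and $M\tau_2=\lambda\tau_2$ for some $\lambda(t)$. Then
\[
-2\lambda\cos\gamma=\tau_2\cdot(M-M^T)\tau_1=\sin\gamma\,\curl u(t,P),
\]
that is,
\begin{equation}\label{strain}
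\lambda=-\tfrac12\tan\gamma\;\curl u(t,P).
\end{equation}
Let $\Lambda(t)=\int_0^t\lambda$. The matrix $D\Phi_t(P)$ multiplies $\tau_1$ by $e^{-\Lambda}$ and $\tau_2$ by $e^\Lambda$. From $\rho(t)\circ\Phi_t=\rho_0$ we obtain
\begin{equation}\label{AB}
A=A_0e^{\Lambda},\qquad B=B_0e^{-\Lambda}.
\end{equation}
Since $\curl u=-\partial_1\rho$, \eqref{AminusB} and \eqref{strain} give $\lambda=A-B$. Therefore both $A$ and $B$ solve $\dot a=a^2-A_0B_0$. Under the hypotheses, the larger of the two increases to $+\infty$ at time $T_P$. The solution cannot remain $C^1$ up to that time.
\end{proof}

\section{Analysis of the linearized operator}

By Lemma~\ref{elliptic}, the operator $L:=\Delta_D^{-1}b\,\partial_1^2$ is bounded on $Y^m$ for every $m\ge2$, and $z+L=\Delta_D^{-1}\mathcal A_z$. Since $b=b(x_2)$, the operator $\mathcal A_z$ is in divergence form. For $z\notin(-\infty,0]$, the multiple $e^{-i(\arg z)/2}\mathcal A_z$ is strongly elliptic.

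\subsection{Complex corner exponents}
For $z\notin(-\infty,0]$ and $P\in\mathcal P$, set
\[
\kappa=\Big(1+\frac{b(P)}z\Big)^{1/2},\quad\re\kappa>0,\qquad
\Gamma=\int_{\vartheta_1}^{\vartheta_2}\frac{d\vartheta}{\kappa^{-1}\cos^2\vartheta+\kappa\sin^2\vartheta}.
\]
The function $\Gamma$ is holomorphic in $\kappa$, and $\re\Gamma>0$. For $\kappa>0$ it is the opening of the image of the tangent sector under $(x_1,x_2)\mapsto(x_1,\kappa x_2)$.

\begin{lemma}\label{exponents}
The exponents of $\mathcal A_z$ at $P$ are the nonzero integer multiples of $\pi/\Gamma$. Let $z\ne0$ and $\re z\ge0$.
\begin{enumerate}
\item[(a)] If $\re z>\sigma_P$, then $\re(\pi/\Gamma)>2$.
\item[(b)] If $\re z>0$, then $\re(\pi/\Gamma)>1$.
\item[(c)] If $z\in(0,\sigma_P)$, then $\Gamma>\pi/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The frozen operator is $z(\kappa^2\partial_1^2+\partial_2^2)$. Put $P$ at the origin and let $\omega_\pm=x_1\pm i\kappa x_2$. These functions do not vanish on $\mathbb R^2\setminus\{0\}$. The homogeneous solutions of degree $\mu\ne0$ are spanned by $\omega_\pm^\mu$, and those of degree zero by $1$ and $\log(\omega_+/\omega_-)$. Moreover,
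\[
\partial_\vartheta\log\frac{\omega_+}{\omega_-}=\frac{2i\kappa}{\cos^2\vartheta+\kappa^2\sin^2\vartheta}.
\]
Hence $\mu$ is an exponent exactly when $\mu\neq0$ and $e^{2i\mu\Gamma}=1$.

We use the following fact. Let $F$ be holomorphic on $\mathbb C\setminus(-\infty,0]$ and positive on $(0,\infty)$, with $\im F\ge0$ in the upper half-plane. By \cite[Theorem 6.2]{SSV},
\[
F(\zeta)=c_0+c_1\zeta+\int_{(0,\infty)}\frac{\zeta}{\zeta+s}\,d\nu(s)
\]
with $c_0,c_1\ge0$ and a positive measure $\nu$. Since $\re(\zeta+s)^{-1}\le(\re\zeta+s)^{-1}$, this implies
\begin{equation}\label{pick}
\re F(\zeta)\ge F(\re\zeta)\qquad\text{for }\re\zeta>0 .
\end{equation}
We also recall that $\arctan$ is holomorphic in the right half-plane, where it has positive real part and preserves the sign of the imaginary part. The three formulas for $\Gamma$ below are elementary for $\kappa>0$ and extend by analyticity.

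\emph{Case 1: the closed sector contains a horizontal direction.} This is the case $\sigma_P\ge0$. With $t_i=|\tan\vartheta_i|$,
\[
\Gamma=\arctan(t_1\kappa)+\arctan(t_2\kappa),\qquad \sigma_P=\frac{b(P)\,t_1t_2}{1-t_1t_2}.
\]
If $\im z>0$, then $\im\kappa<0$ and $\im\Gamma<0$. So \eqref{pick} applies to $1/\Gamma$ as a function of $z$. For real $z>0$ we have $\Gamma<\pi$. Also $\Gamma-\pi/2$ has the sign of $t_1t_2\kappa^2-1$, which is the sign of $\sigma_P-z$. This proves (a)--(c).

In the remaining cases $\sigma_P<0$, so it suffices to prove (a). Note that $\re\kappa^2\ge1$.

\emph{Case 2: the closed sector contains a vertical direction.} With $t_i=|\cot\vartheta_i|$,
\[
\Gamma=\arctan(t_1/\kappa)+\arctan(t_2/\kappa).
\]
Now \eqref{pick} applies to $F=1/\Gamma$ as a function of $\zeta=\kappa^2$. As $F$ increases on $(0,\infty)$, we get $\re(1/\Gamma)\ge F(1)=1/\gamma_P>2/\pi$.

\emph{Case 3: both edges lie in one open quadrant.} Here
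\[
\Gamma=\arctan(1/Z),\qquad Z=\frac{\kappa^{-1}\cos\vartheta_1\cos\vartheta_2+\kappa\sin\vartheta_1\sin\vartheta_2}{\sin\gamma_P}.
\]
Both trigonometric products are positive and $|\arg\kappa|<\pi/4$, so $|\arg Z|<\pi/4$. Apply \eqref{pick} to $F(\zeta)=1/\arctan(\zeta^{-1/2})$ at $\zeta=Z^2$, and note that $F>2/\pi$ on $(0,\infty)$.
\end{proof}

\begin{proposition}\label{spectrum}
Let $m\ge2$. If $z\ne0$, $\re z\ge0$ and $\re z>\sigma$, then $z+L$ is invertible on $Y^m$. For every $\eta>0$ and $t\ge0$,
\begin{align}
\|e^{-tL}f\|_{Y^m}&\le C_\eta e^{(\max\{\sigma,0\}+\eta)t}\|f\|_{Y^m},\label{growth}\\
\|e^{-tL}f\|_{K^m_1}&\le C_\eta e^{\eta t}\|f\|_{K^m_1}\qquad(f|_{\partial\Omega}=0).\label{slow}
\end{align}
\end{proposition}

\begin{proof}
By Lemma~\ref{exponents}(a), Proposition~\ref{kondratiev}(a) applies to $\mathcal A_z$ for all $\beta$ near $2$. Lemma~\ref{transfer} then shows that $\mathcal A_z:Y^m\to V^{m-2}_0$ is onto. It is injective because $Y^m\subset H^1_0(\Omega)$. The growth bound of the semigroup of a bounded operator equals its spectral bound, which gives \eqref{growth}. The same argument with $\beta=1$ and Lemma~\ref{exponents}(b) gives \eqref{slow}.
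\end{proof}

\subsection{Decay in upright domains}

\begin{lemma}\label{sectorial}
Let $\Omega$ be upright and $m\ge2$. There is $\phi_0>\pi/2$ such that
\[
\|(z+L)^{-1}\|_{Y^m\to Y^m}\le C/|z|\qquad\text{for }z\ne0,\ |\arg z|\le\phi_0 .
\]
\end{lemma}

\begin{proof}
We first take $|\arg z|\le3\pi/4$ and $0<|z|\le z_0$, with $z_0$ small. Let $\beta\in\{1,3\}$. Substitute $\chi=w^\beta\phi$ in $\mathcal A_z\chi=g$. By \eqref{strip}, we get the Dirichlet problem
\begin{equation}\label{stripeq}
\phi_{yy}+z\mathcal B\phi=G:=b^{-1}w^{2-\beta}g\qquad\text{on }(0,1)\times\mathbb R .
\end{equation}
Here $\mathcal B$ is the sum of $\nabla\cdot(\mathsf M\nabla)$ and lower order terms, and the matrix $\mathsf M$ is real, symmetric and uniformly positive. All coefficients are independent of $z$ and are bounded together with their derivatives.

For $p,q\ge0$ we have $|p+zq|\ge c(p+|z|q)$. The sesquilinear form $\mathfrak a$ of \eqref{stripeq} therefore satisfies
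\[
|\mathfrak a(\phi,\phi)|\ge c\big(\|\phi_y\|_{L^2}^2+|z|\|\nabla\phi\|_{L^2}^2\big)-C|z|\|\phi\|_{H^1}\|\phi\|_{L^2}\ge c'|z|\|\phi\|_{H^1}^2 .
\]
In the last step we used $\|\phi\|_{L^2}\le\|\phi_y\|_{L^2}$ and the smallness of $z_0$. By the Lax--Milgram lemma there is a unique solution, and $|z|\|\phi\|_{H^1}\le C\|G\|_{H^{-1}}$.

The derivative $\partial_s$ commutes with $\partial_y^2$ and preserves the boundary condition. So $\partial_s^j\phi$ solves \eqref{stripeq} with right side $\partial_s^jG-z[\partial_s^j,\mathcal B]\phi$, as one justifies with difference quotients. For $j\le m-1$ this gives
\[
|z|\|\partial_s^j\phi\|_{H^1}\le C\|G\|_{H^{m-2}}+C\sum_{i<j}|z|\|\partial_s^i\phi\|_{H^1},
\]
and by induction the left side is at most $C\|G\|_{H^{m-2}}$. The coefficient of $\phi_{yy}$ in \eqref{stripeq} is $1+O(z_0)$. Solving for $\phi_{yy}$ and inducting on the number of $y$-derivatives, we obtain $|z|\|\phi\|_{H^m}\le C\|G\|_{H^{m-2}}$.

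The function $\chi=w^\beta\phi$ lies in $H^1_0(\Omega)$, so it is the variational solution. Thus $\mathcal A_z^{-1}:K^{m-2}_{\beta-2}\to K^m_\beta$ has norm at most $C/|z|$ for $\beta=1,3$. Lemma~\ref{transfer} gives the desired bound for these $z$.

Since $\sigma<0$, Proposition~\ref{spectrum} shows that the part of the spectrum of $-L$ in $\{|z|\ge z_0\}$ is a compact subset of $\{\re z<0\}$. It misses the sector $|\arg z|\le\phi_0$ for some $\phi_0\in(\pi/2,3\pi/4]$. On this part of the sector the bound follows from continuity of the resolvent and from the Neumann series for large $|z|$.
\end{proof}

\begin{proposition}\label{lindecay}
Let $\Omega$ be upright, $\ell\ge2$ and $m=2\ell+4$. Let $\tilde b(x_2)$ be smooth with $\|\tilde b-b\|_{C^{m-2}}$ sufficiently small, and set $\tilde L=\Delta_D^{-1}\tilde b\,\partial_1^2$. Then, with $C$ independent of $\tilde b$,
\[
\|e^{-t\tilde L}f\|_{Y^m}+(1+t)^\ell\|e^{-t\tilde L}f\|_{Y^4}\le C\|f\|_{Y^m}\qquad(t\ge0).
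\]
\end{proposition}

\begin{proof}
We have $\tilde L=(I+E)L$, where $E=\Delta_D^{-1}(\tilde b/b-1)\Delta$ has small norm on $Y^4$ and on $Y^m$. Moreover,
\[
z+\tilde L=\big(I+EL(z+L)^{-1}\big)(z+L),
\]
and $L(z+L)^{-1}=I-z(z+L)^{-1}$ is uniformly bounded in the sector. So Lemma~\ref{sectorial} holds uniformly for $\tilde L$ on both spaces. By the standard estimates for bounded analytic semigroups \cite[Section II.4]{EN}, $\|\tilde L^je^{-t\tilde L}\|\le C_jt^{-j}$ for all $j\ge0$.

Let $i\ge2$ with $i+2\le m$, and let $f\in Y^{i+2}$. Solve $\chi_{yy}=w^2\Delta f/\tilde b$ for each $s$, with $\chi=0$ at $y=0,1$. Then $\tilde L\chi=f$ and $\|\chi\|_{Y^i}\le C\|f\|_{Y^{i+2}}$. After $\ell$ such steps, every $f\in Y^m$ is written as $\tilde L^\ell\chi$ with $\|\chi\|_{Y^4}\le C\|f\|_{Y^m}$. Now use the bounds with $j=0$ and $j=\ell$.
\end{proof}

\subsection{Growth from interior perturbations}

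\begin{proposition}\label{lingrowth}
Let $\sigma>0$ and $\sigma_1=3\sigma/4$. There are $\theta\in C_c^\infty(\Omega)$ and $t_n\to\infty$ such that $\psi(t)=-e^{-tL}\Delta_D^{-1}\partial_1\theta$ satisfies
\begin{equation}\label{records}
M_n:=\|\psi(t_n)\|_{Y^2}\ge e^{\sigma_1t_n},\qquad \|\psi(t)\|_{Y^4}\le CM_ne^{-\sigma_1(t_n-t)}\quad(0\le t\le t_n).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: a singular solution.} Take $P$ with $\sigma_P=\sigma$ and fix $z\in(\sigma_1,\sigma)$. By Lemma~\ref{exponents}(c) we may choose $\mu\in(\pi/\Gamma,2)$. In the stretched variables $(x_1,\kappa x_2)$, the operator $\mathcal A_z$ is a positive multiple of the Laplacian plus a term $O(r)\partial_1^2$. Let $(\varrho,\phi)$ be polar coordinates about $P$ in these variables, with $\phi=0$ on the bisector. For small $\eta>0$, consider
\[
\underline g=\varrho^\mu(\cos\mu\phi+\eta).
\]
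Its Laplacian is $\eta\mu^2\varrho^{\mu-2}$, so $\mathcal A_z\underline g>0$ near $P$. The sector about $\phi=0$ on which $\underline g>0$ has opening less than $\Gamma$. Near $P$, its closure therefore lies in $\Omega\cup\{P\}$.

Let $\mathcal G>0$ be the Green function of $-\mathcal A_z$ and fix $x^0\in\Omega$. The maximum principle in a small truncation of that sector gives $\mathcal G(\cdot,x^0)\ge c\underline g$. Take $x^n\to P$ on the bisector, so that $\mathcal G(x^n,x^0)\ge c\,r(x^n)^\mu$. By the interior and boundary Harnack inequalities \cite{CFMS}, a subsequence of $\mathcal G(x^n,\cdot)/\mathcal G(x^n,x^0)$ converges locally uniformly to a positive solution $\mathcal K$ that vanishes continuously on $\partial\Omega\setminus\{P\}$. Such a function is not constant on horizontal chords. Hence there is $\theta\in C_c^\infty(\Omega)$ with $\int\mathcal K\,\partial_1\theta\ne0$. It follows that $|\mathcal A_z^{-1}\partial_1\theta(x^n)|\ge c\,r(x^n)^\mu$ for large $n$. Since $\mu<2$, we conclude that $\mathcal A_z^{-1}\partial_1\theta\notin Y^2$.

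\emph{Step 2: choice of $t_n$.} If $e^{-\sigma_1t}\|\psi(t)\|_{Y^2}$ were bounded, then $-\int_0^\infty e^{-zt}\psi\,dt$ would lie in $Y^2$ and would equal $\mathcal A_z^{-1}\partial_1\theta$. So this function is unbounded. Choose $t_n\to\infty$ at which it is at least $1$ and equals its maximum over $[0,t_n]$. Then \eqref{records} holds with $Y^2$ in place of $Y^4$.

\emph{Step 3: higher norms.} For each $j$,
\[
(\partial_t+L)(\varphi_j\psi)=\Delta_D^{-1}g_j,\qquad g_j=-[\Delta,\varphi_j]L\psi+b[\partial_1^2,\varphi_j]\psi .
\]
For $m\ge3$ we have $\|g_j\|_{m-2,0}\le C\|\psi\|_{Y^{m-1}}$. Both $g_j$ and $\varphi_j\psi$ are supported in the $j$th cell, so
\[
2^j\|g_j\|_{K^{m-2}_{-1}}\simeq\|g_j\|_{m-2,0},\qquad 2^j\|\varphi_j\psi\|_{K^m_1}\simeq\|\varphi_j\psi\|_{m,2}.
\]
Apply Proposition~\ref{kondratiev}(a) and \eqref{slow} with $\eta=\sigma_1/2$, and take the supremum over $j$:
\[
\|\psi(t)\|_{Y^m}\le Ce^{\sigma_1t/2}+C\int_0^te^{\sigma_1(t-t')/2}\|\psi(t')\|_{Y^{m-1}}\,dt'.
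\]
Using this with $m=3$ and then $m=4$ proves \eqref{records}.
\end{proof}

\section{Nonlinear estimates in Lagrangian variables}

Let $\rho_0\in C^\infty(\Ob)$, and let $X_0$ be either the identity or the map of Lemma~\ref{labels}. Set
\[
X(t)=\Phi_t\circ X_0=\id+\xi(t),\qquad v=\partial_t\xi=u\circ X,\qquad \chi=\Delta_D^{-1}\curl\xi .
\]
For vector fields we abbreviate $\|\cdot\|_k=\|\cdot\|_{k,1}$. By \eqref{conormal}, $v$ is locally bounded in time in every $V^k_1$. It is continuous in $V^0_1$, so interpolation gives $\xi\in C^1([0,T^*);V^k_1)$ for all $k$. The function $\rho(t)\circ X(t)$ does not depend on $t$. We write it as $\bar\rho(x_2)+\theta_0$, where $\bar\rho$ and $\theta_0$ are smooth on $\Ob$. Put $\tilde b=-\bar\rho'$ and $\tilde L=\Delta_D^{-1}\tilde b\,\partial_1^2$.

\begin{proposition}\label{lagrange}
Let $k\ge3$, $\|\tilde b-b\|_{C^{k-1}}\le1$ and $\|\theta_0\|_{C^k}\le1$. There are $\delta,C>0$ such that, whenever $\|\xi(t)\|_3\le\delta$,
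\begin{gather}
C^{-1}\|\xi\|_k\le\|\chi\|_{Y^{k+1}}\le C\|\xi\|_k,\qquad \|v\|_k\le C\big(\|\xi\|_k+\|\theta_0\|_{C^k}\big),\label{equiv}\\
\partial_t\chi+\tilde L\chi=-\Delta_D^{-1}\partial_1\theta_0+N,\qquad
\|N\|_{Y^{k+1}}\le C\big(\|\xi\|_3+\|\theta_0\|_{C^k}\big)\|\xi\|_k.\label{chi}
\end{gather}
If $\|\xi(t)\|_3\le\delta$ on all of $[0,T^*)$, then $T^*=\infty$.
\end{proposition}

\begin{proof}
\emph{The displacement.} Since $\det DX=1$, we have $\dv\xi=-\{\xi_1,\xi_2\}$. On $\partial\Omega$ we have $d(x+\xi)=d(x)=0$, and therefore
\[
\xi\cdot\nabla d=-Q,\qquad Q=\int_0^1(1-\tau)D^2d(x+\tau\xi)[\xi,\xi]\,d\tau .
\]
Moser's composition estimate on each cell gives $\|D^2d(x+\tau\xi)\|_{k,0}\le C(1+\|\xi\|_k)$. By \eqref{product}, $\|Q\|_{k,2}\le C\|\xi\|_3\|\xi\|_k$. Near the corners $|\nabla d|\simeq r$, so there is a field $\mathbf m\in V^k_{-1}$ that equals $\nabla d/|\nabla d|^2$ on $\partial\Omega\setminus\mathcal P$. Apply \eqref{divcurl} with $W=-Q\mathbf m$:
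\begin{equation}\label{zeta}
\zeta:=\xi-\nabla^\perp\chi\quad\text{satisfies}\quad\|\zeta\|_k\le C\|\xi\|_3\|\xi\|_k .
\end{equation}
For small $\delta$, this and Lemma~\ref{elliptic} give the first part of \eqref{equiv}.

\emph{The velocity.} Differentiating the two constraints in time gives
\[
\dv v=-\{v_1,\xi_2\}-\{\xi_1,v_2\}\ \text{ in }\Omega,\qquad
v\cdot\nabla d=-\int_0^1D^2d(x+\tau\xi)[\xi,v]\,d\tau\ \text{ on }\partial\Omega .
\]
The bracket is invariant under $X$, and $\curl u=-\partial_1\rho$ can be written as $\sum_i\{u_i,x_i\}=-\{\rho,x_2\}$. Composing with $X$, we get
\begin{equation}\label{curl}
\curl v+\sum_i\{v_i,\xi_i\}=-(\partial_1\rho)\circ X=-\tilde b\,\partial_1\xi_2-\partial_1\theta_0-\{\theta_0,\xi_2\}.
\end{equation}
Lemma~\ref{elliptic} and \eqref{product} now yield
\[
\|v\|_k\le C\big(\|\xi\|_k+\|\theta_0\|_{C^k}+\|\xi\|_3\|v\|_k+\|v\|_3\|\xi\|_k\big).
\]
For $k=3$ the last two terms are absorbed on the left. Inserting the resulting bound on $\|v\|_3$ proves the second part of \eqref{equiv} for general $k$.

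\emph{The equation for $\chi$.} We have $\curl v=\Delta\partial_t\chi$ and $\xi_2=\partial_1\chi+\zeta_2$. So \eqref{curl} is the equation in \eqref{chi}, with
\[
N=-\Delta_D^{-1}\Big(\tilde b\,\partial_1\zeta_2+\{\theta_0,\xi_2\}+\sum_i\{v_i,\xi_i\}\Big).
\]
Its bound follows from \eqref{product}, \eqref{equiv} and \eqref{zeta}.

Finally, $(\nabla\rho)\circ X=(DX)^{-T}\nabla(\bar\rho+\theta_0)$ is bounded while $\|\xi\|_3\le\delta$. The last claim follows from \eqref{BKM}.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:blowup}]
\textbf{Part (i).} Let $\sigma_P>0$. For small $\eps_0$, both $A_0$ and $B_0$ are close to $\sigma_P/2$ and hence positive. They are distinct by \eqref{AminusB}, so Proposition~\ref{ode} applies. If $\sigma_P=0$, then one of $A_0,B_0$ vanishes for all data. By \eqref{AminusB} the other is positive for one sign of $\partial_1\rho_0(P)$, and Proposition~\ref{ode} applies again.

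\textbf{Part (ii).} For $A_0,B_0>0$, the integral in \eqref{TP} is
\[
T_P=\frac1{2\sqrt{A_0B_0}}\log\frac{(\sqrt{A_0}+\sqrt{B_0})^2}{|A_0-B_0|}.
\]
Here $A_0,B_0=\sigma/2+O(\eps)$, and $|A_0-B_0|$ is a fixed positive multiple of $\eps$. Therefore $T^*\le\sigma^{-1}\log(1/\eps)+O(1)$.

For the lower bound, take $X_0=\id$, $\bar\rho=\rho_s$, $\theta_0=\eps\theta$ and $k=3$ in Proposition~\ref{lagrange}. Fix $\eta>0$ and let $\delta_1\le\delta$. As long as $\|\xi\|_3\le\delta_1$, Duhamel's formula and \eqref{growth} give
\[
\|\xi(t)\|_3\le C_*\int_0^te^{(\sigma+\eta)(t-t')}\big(\eps+\delta_1\|\xi(t')\|_3\big)\,dt',
\]
where $C_*$ does not depend on $\eps$ or $\delta_1$. Choose $\delta_1$ so that $C_*\delta_1\le\eta$. Gr\"onwall's inequality yields $\|\xi(t)\|_3\le C\eps e^{(\sigma+2\eta)t}$. Since $T^*<\infty$, Proposition~\ref{lagrange} shows that $\|\xi\|_3$ reaches $\delta_1$ before time $T^*$. Hence
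\[
T^*\ge\frac{\log(1/\eps)-C}{\sigma+2\eta}.
\]
Let $\eps\to0$ and then $\eta\to0$.

\textbf{Part (iii).} We use the usual argument for passing from linear to nonlinear instability; compare \cite[Section 5.1]{H}. Take $\theta,\psi,t_n,M_n$ from Proposition~\ref{lingrowth}. For a small $\eta>0$, put
\[
\eps_n=\eta/M_n,\qquad E(t)=\eta e^{-\sigma_1(t_n-t)}.
\]
Then $\eps_n\to0$, and $\eps_n\le E\le\eta$ on $[0,t_n]$. With $X_0=\id$, $\bar\rho=\rho_s$ and $\theta_0=\eps_n\theta$, equation \eqref{chi} gives
\[
\chi(t)=\eps_n\int_0^t\psi(t')\,dt'+\chi^{(2)}(t),\qquad \chi^{(2)}(t)=\int_0^te^{-(t-t')L}N(t')\,dt'.
\]
By \eqref{records}, the first term is at most $CE(t)$ in $Y^4$. Suppose $\|\xi\|_3\le C_1E$ on $[0,t]$, with $C_1\eta\le\delta$. Then $\|N\|_{Y^4}\le C(C_1)E^2$. We use \eqref{growth} with rate $5\sigma/4$, which is less than $2\sigma_1$, and obtain
\[
\|\chi^{(2)}(t)\|_{Y^4}+\|\partial_t\chi^{(2)}(t)\|_{Y^4}\le C(C_1)E(t)^2 .
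\]
Choose $C_1$ large and then $\eta$ small, both independently of $n$. By continuity, these bounds persist up to $t_n$, and $t_n<T^*$. At time $t_n$,
\[
\eta-C\eta^2\le\|\partial_t\chi\|_{Y^2}\le C\|\curl v\|_{L^\infty}\le C\|\partial_1\rho\|_{L^\infty}+C\eta^2,
\]
where the last inequality uses \eqref{curl} and \eqref{equiv}. For small $\eta$ this proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Let $k=2\ell+3$ and take $X_0$ from Lemma~\ref{labels}. We may then choose $\bar\rho=\rho_0^*$ and $\theta_0=0$, and we have
\[
\|\xi(0)\|_k+\|\tilde b-b\|_{C^k}\le C\eps .
\]
In particular, Proposition~\ref{lindecay} applies with $m=k+1$. Define the continuous function
\[
\mathcal M(t)=\sup_{t'\le t}\big(\|\xi(t')\|_k+(1+t')^\ell\|\xi(t')\|_3\big).
\]
While $\mathcal M(t)\le\delta$, \eqref{chi} gives $\|N(t')\|_{Y^{k+1}}\le C\mathcal M(t)^2(1+t')^{-\ell}$ for $t'\le t$. By Duhamel's formula and \eqref{equiv},
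\begin{align*}
\|\xi(t)\|_k&\le C\eps+C\mathcal M(t)^2\int_0^t(1+t')^{-\ell}\,dt',\\
\|\xi(t)\|_3&\le C\eps(1+t)^{-\ell}+C\mathcal M(t)^2\int_0^t(1+t-t')^{-\ell}(1+t')^{-\ell}\,dt'.
\end{align*}
Since $\ell\ge2$, we get $\mathcal M\le C\eps+C\mathcal M^2$. For small $\eps$, continuity implies $\mathcal M\le C\eps$ on $[0,T^*)$. Hence $T^*=\infty$ by Proposition~\ref{lagrange}. Finally,
\[
(\rho-\rho_0^*)\circ X=\rho_0^*(x_2)-\rho_0^*(x_2+\xi_2),\qquad u\circ X=v .
\]
Both right sides are bounded in $W^{1,\infty}$ by $C\|\xi\|_3$, and $X$ is uniformly bi-Lipschitz. This proves \eqref{decay}. The bound on $\rho_0^*-\rho_s$ is part of Lemma~\ref{labels}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The case $\sigma\ge0$ follows from Theorem~\ref{thm:blowup}(i). Suppose $\sigma<0$. At every corner, both edges then ascend strictly or both descend strictly. By convexity, each corner is the unique lowest or the unique highest point of $\Ob$. So there are exactly two corners, which excludes triangles. A horizontal tangent at a smooth boundary point would give another lowest or highest point. Both arcs are therefore smooth graphs over $x_2$, up to their endpoints. The width has simple zeros because the angles are positive. Thus $\Omega$ is upright and Theorem~\ref{thm:stable} applies.
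\end{proof}

\appendix
\section{The Boussinesq system}\label{app}
For $\nu\ge0$, consider
\begin{equation}\label{bouss}
\omega_t+u\cdot\nabla\omega+\nu\omega=-\partial_1\rho,\qquad \rho_t+u\cdot\nabla\rho=0,\qquad u=\nabla^\perp\Delta_D^{-1}\omega ,
\end{equation}
where the vorticity equation is understood along trajectories. For $\nu>0$, Bianchini--Conti \cite{BC} proved that the linear stratification on $\mathbb T\times\mathbb R$ is asymptotically stable. A corner with $\sigma_P>0$ rules this out for every value of $\nu$.

\begin{proposition}
Let $\sigma_P>0$ and let $\|\rho_0-\rho_s\|_{C^1}$ be small. There is at most one value of $\omega_0(P)$ for which \eqref{bouss} can have a solution with $\rho,u\in C([0,\infty);C^1(\Ob))$.
\end{proposition}

\begin{proof}
The identities \eqref{AminusB}, \eqref{strain} and \eqref{AB} do not use Darcy's law. Together with the vorticity equation at $P$, they give
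\[
\ddot\Lambda+\nu\dot\Lambda=A_0e^\Lambda-B_0e^{-\Lambda},\qquad \Lambda(0)=0,\quad\dot\Lambda(0)=-\tfrac12\tan\gamma_P\,\omega_0(P),
\]
where $A_0,B_0>0$. Suppose two different values of $\dot\Lambda(0)$ give global solutions. Let $D$ be their difference, with $\dot D(0)>0$. While $D\ge0$,
\[
\ddot D+\nu\dot D\ge4\sqrt{A_0B_0}\sinh(D/2)\ge cD^3 .
\]
Thus $\dot D>0$ for all time. Choose $\eta>0$ with $\dot D(1)>\eta D(1)^2$ and $\nu\eta/D(1)+2\eta^2<c$. At any time $t>1$ where $\dot D=\eta D^2$, we have $\frac d{dt}(\dot D-\eta D^2)>0$. Hence $\dot D>\eta D^2$ for all $t\ge1$. So $D$ blows up in finite time, a contradiction.
\end{proof}

\end{document}
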